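\documentclass[10pt]{amsart}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\def\Sym{\operatorname{Sym}}
\def\dlog{\operatorname{dlog}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Linear spaces, logarithmic forms and single exchanges of bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{intro}

Let $V_1,\dots,V_m$ be subspaces of a finite dimensional vector space over a field $K$. Consider the vectors $p\in\NN^m$ such that
$$\sum_{i\in X}p_i\leq\dim\sum_{i\in X}V_i\quad\mbox{ for every } X\subseteq\{1,\dots,m\},$$
with equality for $X=\{1,\dots,m\}$. They form the base set $P$ of a discrete polymatroid, which is said to be representable over $K$. Examples are the matroids representable over $K$ and, for $K$ infinite, the transversal polymatroids. The Minkowski sum $P+Q$ of two representable base sets is representable. We write $kP$ for the sum of $k$ copies of $P$, and $e_1,\dots,e_m$ for the unit vectors of $\NN^m$.

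We study how far one can go by exchanging one element at a time when $K$ has characteristic $0$.

\subsection*{White's conjectures}
White \cite{Wh} conjectured that two sequences of bases of a matroid with the same sum are joined by a chain of symmetric exchanges. A weaker conjecture of his allows any two bases to be replaced by two others with the same sum. It says that the base ring is defined by quadrics. Herzog and Hibi \cite{HH} extended the problem to polymatroids, and asked also about the Koszul property and about Gr\"obner bases of quadrics.

Conca \cite{C} proved that the base rings of transversal polymatroids are Koszul. The symmetric exchange conjecture is known for graphic \cite{Bl} and strongly base orderable \cite{LM} matroids. Ercan \cite{Er} has recently proved it for regular and split matroids, following work on pairs of bases \cite{FRS,BMS}. On the other hand, Larson \cite{La} has found a binary matroid for which it fails for a pair of bases, and the toric ideal of the Fano matroid has no Gr\"obner basis of quadrics \cite{B+,D+}.

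Our main result says that, in characteristic $0$, symmetric exchanges suffice as soon as two fixed positions of the sequence may be rearranged freely. Moreover, these two positions may share their elements with a second, unrelated, polymatroid.

\begin{theorem}
\label{main}
Let $P,Q\subset\NN^m$ be base sets representable in characteristic $0$, and let $k\geq2$. Any two sequences $(p_1,\dots,p_k,q)\in P^k\times Q$ with the same sum are joined, inside $P^k\times Q$, by a chain of moves of the following two kinds:
\begin{itemize}
\item[(a)] replace $(p_1,p_2,q)$ by another triple with the same sum;
\item[(b)] for some $j\geq3$ and some $s,t$, replace $(p_1,p_j)$ by $(p_1+e_s-e_t,\ p_j-e_s+e_t)$.
\end{itemize}
\end{theorem}

The sequences are ordered, and permuting their terms is not one of the moves. The case $Q=\{0\}$ is allowed. In particular, the theorem implies the quadratic form of White's conjecture for $P$, see \ref{quadrics}.

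\subsection*{Common bases}
Two common bases of a pair of matroids need not be joined by single exchanges, as the two perfect matchings of a square show. Kobayashi, Mahara and Schwarcz \cite{KMS} proved that they are joined in the case of unions of arborescences. For a matroid and its dual the question is White's conjecture for an ordered pair of bases. So Larson's example shows that the bases whose complement is a basis may be disconnected. In characteristic $0$ this cannot happen once the complement has room for two bases.

\begin{corollary}
\label{common}
Let $P,Q\subset\NN^m$ be base sets representable in characteristic $0$.
\begin{itemize}
\item[(1)] For every $a\geq1$ and $u\in\NN^m$, the set
$$aP\cap(u-2P-Q)$$
is connected by steps of the form $e_s-e_t$.
\item[(2)] Let $M$ be a matroid representable in characteristic $0$ whose ground set is a disjoint union of $k\geq3$ bases. The bases of $M$ which occur in such partitions are connected by exchanges of one element.
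\end{itemize}
\end{corollary}

We do not settle White's quadratic conjecture for arbitrary matroids, nor the Koszul question. We also do not know whether, for $Q=\{0\}$, the moves (a) can be replaced by symmetric exchanges. Representability and characteristic $0$ are both essential to our argument.

\subsection*{}
The plan of the proof is the following. To a function which is invariant under the moves we attach a logarithmic form on a linear space of relations, with polynomial coefficients. By induction its residues vanish to second order along certain subspaces. Section \ref{union} shows that these subspaces are sparse, and Section \ref{vanish} shows that the form must then be zero. In Section \ref{forms} we deduce that the function is constant. The applications are in Section \ref{rings}.

The tools are classical. The generic representation of a union of matroids goes back to Edmonds and to Piff and Welsh, see \cite[Chap.~11]{O}. Induction on residues of logarithmic forms is standard for hyperplane arrangements \cite{OT}. In Section \ref{vanish} we treat a parabolic bundle \cite{MS} on a ramified cover, as in \cite{Bi}, and use the semistability of tensor products to bound multiplicities, an idea found in \cite{FW}.

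\section{The union matroid}
\label{union}

Up to the end of Section \ref{forms}, the field $K$ is algebraically closed of characteristic $0$. Let $E$ be a finite set, and let $(v_e)_{e\in E}$ and $(w_e)_{e\in E}$ be families of vectors spanning spaces $V$ and $W$ of dimensions $r$ and $s$. For $S\subseteq E$ let $V_S$ and $W_S$ be the spans of the vectors indexed by $S$, and let $r(S)$ and $s(S)$ be their dimensions. Set
$$Z_S=\Big\{c\in K^S:\sum_{e\in S}c_ev_e=0\Big\},\qquad
Z'_S=\Big\{c\in K^S:\sum_{e\in S}c_ew_e=0\Big\}.$$
We call $S$ a basis of $V$ if the $v_e$ with $e\in S$ form one, and similarly for $W$.

For $x=(x_{e1},x_{e2},x_{e3})_{e\in E}$ set
$$g_e(x)=(x_{e1}v_e,\ x_{e2}v_e,\ x_{e3}w_e)\in V\oplus V\oplus W.$$
Let $R$ be the matroid of the vectors $g_e(x)$ for general $x$. Laplace expansion shows that a set is independent in $R$ if and only if it is a disjoint union of two sets which are independent for $v$ and one which is independent for $w$. By the matroid union theorem \cite[Chap.~11]{O}, this holds if and only if
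\begin{equation}
\label{edm}
|X|\leq 2r(X)+s(X)
\end{equation}
for all its subsets $X$. Put
$$\Lambda_S(x)=\Big\{\lambda\in K^S:\sum_{e\in S}\lambda_eg_e(x)=0\Big\},$$
and let $\nu(S)$ be the dimension of this space for general $x$. We call $S$ cyclic if it is a union of circuits of $R$. Equivalently, no coordinate $\lambda_e$ vanishes identically on $\Lambda_S(x)$.

\begin{lemma}
\label{span}
If $S$ is cyclic and $x$ is general, then the $g_e(x)$ with $e\in S$ span $V_S\oplus V_S\oplus W_S$. In particular $\nu(S)=|S|-2r(S)-s(S)$.
\end{lemma}

\begin{proof}
A circuit $X$ violates (\ref{edm}), so its rank $|X|-1$ is at least $2r(X)+s(X)$. This proves the assertion for circuits. The general case follows by summing over the circuits contained in $S$.
\end{proof}

Let $S$ be cyclic and non-empty. We divide $S$ into \emph{classes}, putting $e$ and $f$ in the same class if $\lambda_e$ and $\lambda_f$ are proportional on $\Lambda_S(x)$. The classes are the same for all general $x$. If $\Pi$ is a class, then $S\setminus\Pi$ is cyclic, and $\Lambda_{S\setminus\Pi}(x)$ is the hyperplane of $\Lambda_S(x)$ defined by any $\lambda_e$ with $e\in\Pi$.

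Consider the variety
$$Y_S=\{(x,\lambda)\in (K^3)^S\times(K^*)^S:\lambda\in\Lambda_S(x)\}$$
and the functions
$$c_e=\lambda_ex_{e1},\qquad c'_e=\lambda_ex_{e2},\qquad c''_e=\lambda_ex_{e3}$$
on it. We will use two facts. First, $(c,c',c'',\lambda)$ is an isomorphism
$$Y_S\simeq Z_S\times Z_S\times Z'_S\times(K^*)^S,$$
so $Y_S$ is irreducible. Second, $x:Y_S\to(K^3)^S$ is dominant, because $S$ is cyclic.

\begin{lemma}
\label{special}
Let $T\subseteq E$ have $2r+s+1$ elements and rank $2r+s$ in $R$, and let $S$ be the circuit it contains. Let $\ell\in K^T$. Assume that $\sum_{e\in D}\ell_ez_e=0$ for $z\in Z_D$ whenever
$$T=D\sqcup A\sqcup C,$$
where $D$ spans $V$, $A$ is a basis of $V$ and $C$ is a basis of $W$. Then $\sum_{e\in S}\ell_ez_e=0$ for every $z\in Z_S$.
\end{lemma}

\begin{proof}
Take the square matrix with columns $(\ell_ex_{e1},g_e(x))$, $e\in T$. Expand its determinant along the three groups of rows containing $x_{e1}$, $x_{e2}$ and $x_{e3}$. Up to sign, the coefficients are
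$$\det(\ell_e,v_e)_{e\in D}\ \det(v_e)_{e\in A}\ \det(w_e)_{e\in C},$$
where $T=D\sqcup A\sqcup C$. They vanish by assumption.

For general $x$ the kernel of the matrix is therefore the line $\Lambda_T(x)=\Lambda_S(x)$. Hence $\sum_{e\in S}\ell_ec_e$ vanishes on a dense subset of $Y_S$, and so on all of it. It remains to recall that $c:Y_S\to Z_S$ is surjective.
\end{proof}

For a class $\Pi$ of $S$, let $H_\Pi\subseteq Z_S^*$ be the span of the coordinate functions indexed by $\Pi$. The two copies of $V$ in the definition of $R$ are responsible for the factor $2$ in the next statement.

\begin{proposition}
\label{sparse}
Let $S$ be cyclic and non-empty. For every non-zero subspace $U$ of $Z_S^*$ one has
$$\sum_\Pi\dim(U\cap H_\Pi)<2\dim U,$$
where $\Pi$ runs over the classes of $S$.
\end{proposition}

\begin{proof}
Let $u_1,\dots,u_d$ be a basis of $U$. The $2d$ functions $u_i(c)$, $u_i(c')$ on $Y_S$ are algebraically independent. So their ratios generate a field $F(U)\subseteq K(Y_S)$ of transcendence degree $2d-1$.

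Fix a class $\Pi$. By \ref{span}, for general $x$ the $g_e(x)$ with $e\in S\setminus\Pi$ span a space $N$ which does not depend on $x$. The linear relations modulo $N$ among the $g_e(x)$ with $e\in\Pi$ are the restrictions to $\Pi$ of the elements of $\Lambda_S(x)$, and so they form a line. By Cramer's rule, the ratios $\lambda_e/\lambda_f$ with $e,f\in\Pi$ belong to the field
$$K_\Pi=K(x_{e1},x_{e2},x_{e3}:e\in\Pi).$$
Consequently $F(U\cap H_\Pi)\subseteq K_\Pi$ whenever $d_\Pi=\dim(U\cap H_\Pi)$ is positive.

Since $x$ is dominant, the fields $K_\Pi$ are generated by disjoint subsets of an algebraically independent set. Hence the transcendence degrees of the fields $F(U\cap H_\Pi)$ add up in their compositum, which lies in $F(U)$. We get
$$\sum_\Pi d_\Pi\leq\sum_{d_\Pi>0}(2d_\Pi-1)\leq 2d-1.$$
\end{proof}

\section{A vanishing lemma}
\label{vanish}

The slope of a vector bundle on a smooth projective curve is its degree divided by its rank. A non-zero bundle $\mathcal E$ has a unique largest subbundle of maximal slope, and we denote that slope by $\mu_{\max}(\mathcal E)$. In characteristic $0$ a tensor product of semistable bundles is semistable, see \cite[1.3.4 and 3.1.4]{HL} for these facts. Using Harder--Narasimhan filtrations one deduces that
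$$\mu_{\max}(\mathcal E^{\otimes d})=d\,\mu_{\max}(\mathcal E).$$
Since $\Sym^d\mathcal E$ is a direct summand of $\mathcal E^{\otimes d}$, it follows that
\begin{equation}
\label{tensor}
H^0(\Sym^d\mathcal E)=0\quad\mbox{ if } \mu_{\max}(\mathcal E)<0 \mbox{ and } d\geq1.
\end{equation}

\begin{lemma}
\label{key}
Let $H_1,\dots,H_b$ be subspaces of a finite dimensional space $H$ such that
$$\sum_j\dim(U\cap H_j)<2\dim U$$
for every non-zero subspace $U\subseteq H$. Let $t_1,\dots,t_b\in K$ be distinct and let $a,d\geq1$. Let $\Phi(t)$ be a rational function with values in $\Sym^d(H^{\oplus a})$ such that:
\begin{itemize}
\item[(1)] its poles are simple and lie among the $t_j$;
\item[(2)] its residue at $t_j$ is in the square of the ideal generated by $H_j^{\oplus a}$;
\item[(3)] it vanishes to order at least $d$ at infinity.
\end{itemize}
Then $\Phi=0$.
\end{lemma}

\begin{proof}
We may assume $H\neq0$. After adding points with $H_j=0$, we may also assume that $b$ is even and positive. Let $\pi:\Gamma\to\PP^1$ be the double cover branched at the $t_j$. Let $\gamma_j$ be the point over $t_j$ and $y_j$ a local parameter there. Define a bundle $\mathcal E\supseteq H\otimes\OO_\Gamma$ by adjoining the sections $y_j^{-1}H_j$ at each $\gamma_j$, and put
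$$\mathcal G=\mathcal E\otimes\pi^*\OO_{\PP^1}(-1).$$
The function $t-t_j$ has order $2$ at $\gamma_j$. Thus (1), (2) and (3) imply that $\pi^*\Phi$ is a global section of $\Sym^d(\mathcal G^{\oplus a})$. By (\ref{tensor}) it is enough to prove that $\mu_{\max}(\mathcal G)<0$, that is, $\mu_{\max}(\mathcal E)<2$.

Let $\mathcal F\subseteq\mathcal E$ be the largest subbundle of maximal slope, and let $\rho$ be its rank. By uniqueness it is stable under the covering involution. So its generic fibre is a subspace of $H\otimes K(\Gamma)$ defined over $K(t)$. Let $\mathcal F_0\subseteq H\otimes\OO_{\PP^1}$ be the corresponding subbundle, and write
$$\mathcal F_0\simeq\OO(-\delta_1)\oplus\dots\oplus\OO(-\delta_\rho),\qquad \delta=\delta_1+\dots+\delta_\rho.$$
The $i$-th summand is embedded by a binary form of degree $\delta_i$ with coefficients in $H$. These coefficients span a space $U$ of dimension at most $\rho+\delta$, which contains every fibre $\mathcal F_0(t)$.

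The local sections of $\mathcal F$ at $\gamma_j$ are the $y_j^{-1}\sigma$, where $\sigma$ is a local section of $\pi^*\mathcal F_0$ with $\sigma(\gamma_j)\in H_j$. Away from the $\gamma_j$ the bundles $\mathcal F$ and $\pi^*\mathcal F_0$ coincide. Hence
$$\deg\mathcal F=-2\delta+\sum_j\dim(\mathcal F_0(t_j)\cap H_j)<-2\delta+2\dim U\leq2\rho.$$
\end{proof}

\begin{example}
\label{char2}
The lemma is false in characteristic $2$. Let $H$ have basis $y,z$ and let $H_1,H_2,H_3$ be spanned by $y$, $z$ and $y+z$. The hypotheses hold, with $a=1$ and $d=2$, for
$$\Phi(t)=\frac{y^2}{t-t_1}+\frac{z^2}{t-t_2}+\frac{(y+z)^2}{t-t_3}.$$
\end{example}

\section{Packings and logarithmic forms}
\label{forms}

We keep the notation of Section \ref{union} and fix $a\geq1$. A \emph{packing} is an ordered partition
$$E=A_1\sqcup A_2\sqcup C\sqcup B_1\sqcup\dots\sqcup B_a$$
in which $C$ is a basis of $W$ and all the other parts are bases of $V$. A \emph{move} passes from one packing to another, either by changing only $A_1,A_2,C$, or by swapping one element of $A_1$ with one element of some $B_i$. The aim of this section is:

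\begin{theorem}
\label{pack}
Any two packings are joined by a chain of moves.
\end{theorem}

We assume that a packing exists. We also assume that $r>0$, since otherwise there is only one. Let $\chi$ be a $K$-valued function on packings which is invariant under the moves. We have to show that it is constant.

Fix a general $x$ and write $\Lambda_S$ for $\Lambda_S(x)$, regarded as a subspace of $K^E$. The space $\Lambda=\Lambda_E$ has dimension $n=ar$. For $S\subseteq E$ put $\widehat S=S\times\{1,\dots,a\}$. For $\epsilon=(e,i)\in\widehat E$, let $v_\epsilon$ be the copy of $v_e$ in the $i$-th summand of $V^{\oplus a}$, and let $\lambda_\epsilon=\lambda_e\in\Lambda^*$.

We call a sequence $I=(\epsilon_1,\dots,\epsilon_n)$ admissible if the $v_{\epsilon_j}$ form a basis of $V^{\oplus a}$ and the $\lambda_{\epsilon_j}$ form a basis of $\Lambda^*$. The second condition says that the underlying elements of $E$ are distinct and that their complement is a basis of $R$. So $I$ is admissible exactly when it lists the parts $B_1,\dots,B_a$ of a packing. Since $\chi$ depends only on these parts, $\chi(I)$ is defined. Set
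$$\eta(I)=\chi(I)\det(v_{\epsilon_1},\dots,v_{\epsilon_n})$$
if $I$ is admissible, and $\eta(I)=0$ otherwise. The function $\eta$ is alternating.

Let $J$ be a sequence of $n-d$ elements of $\widehat E$, with $d\geq1$, such that the $\lambda_\epsilon$ with $\epsilon\in J$ are linearly independent. Their common kernel is $\Lambda_S$ for a unique cyclic set $S=S(J)$, and $\nu(S)=d$. Denote by $c_\epsilon$, $\epsilon\in\widehat S$, the coordinate functions on $Z_S^{\oplus a}$, and define
$$\Omega_J=\frac1{d!}\sum_{\epsilon_1,\dots,\epsilon_d\in\widehat S}
\eta(J,\epsilon_1,\dots,\epsilon_d)\ c_{\epsilon_1}\cdots c_{\epsilon_d}\
\dlog\lambda_{\epsilon_1}\wedge\dots\wedge\dlog\lambda_{\epsilon_d}.$$
This is a rational differential form of top degree on $\Lambda_S$. Its coefficients are polynomial functions of degree $d$ on $Z_S^{\oplus a}$.

\begin{proposition}
\label{zero}
One has $\Omega_J=0$ for every such $J$.
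\end{proposition}

\begin{proof}
We use induction on $d$.

Let $d=1$. Remove from $E$ the elements underlying $J$. The remaining set $T$ is as in \ref{special}, and its circuit is $S$. All the $\dlog\lambda_e$ with $e\in S$ agree on the line $\Lambda_S$. Fix $i$ and put $\ell_e=\eta(J,(e,i))$ for $e\in T$. We must show that $\sum_{e\in S}\ell_ez_e=0$ for $z\in Z_S$.

For $v\in V$, let $h(v)$ be the determinant of the $v_\epsilon$ with $\epsilon\in J$, followed by the copy of $v$ in the $i$-th summand. If the linear form $h$ is zero, then so is $\ell$. Otherwise $J$ lists bases $B_j$ of $V$ for $j\neq i$, together with an independent set $B'$ of size $r-1$ in position $i$.

Take $T=D\sqcup A\sqcup C$ as in \ref{special} and $z\in Z_D$. For each $e\in D$ with $z_eh(v_e)\neq0$ there is a packing with
$$A_1=D\setminus\{e\},\qquad A_2=A,\qquad B_i=B'\cup\{e\},$$
and with the remaining parts $C$ and $B_j$. Any two of these packings differ by a swap between $A_1$ and $B_i$. So $\chi$ takes a single value $\kappa$ on them, and
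$$\sum_{e\in D}\ell_ez_e=\kappa\sum_{e\in D}h(v_e)z_e=0.$$
Now \ref{special} gives the assertion.

Let $d\geq2$. The form $\Omega_J$ has at most simple poles, along the hyperplanes $\Lambda_{S\setminus\Pi}$ given by the classes $\Pi$ of $S$. A non-zero term of $\Omega_J$ involves at most one element of $\widehat\Pi$. Therefore the residue along $\Lambda_{S\setminus\Pi}$ is
$$\sum_{\epsilon\in\widehat\Pi}c_\epsilon\,\Theta_\epsilon,$$
where $\Theta_\epsilon$ is given by the same formula as $\Omega_{(J,\epsilon)}$, except that its coefficients are regarded as functions on $Z_S^{\oplus a}$.

We have $S(J,\epsilon)=S\setminus\Pi$. By induction, the coefficients of $\Theta_\epsilon$ vanish on $Z_{S\setminus\Pi}^{\oplus a}$. The ideal of this subspace of $Z_S^{\oplus a}$ is generated by $H_\Pi^{\oplus a}$, and it contains $c_\epsilon$. Hence the residue has its coefficients in the square of that ideal.

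Write $\Omega_J=\Psi\,\omega$, where $\omega$ is a constant volume form on $\Lambda_S$. Then $\Psi$ is homogeneous of degree $-d$ in $\lambda$. For general $\lambda^0,\lambda^1\in\Lambda_S$, the line $\lambda^0+t\lambda^1$ meets the hyperplanes $\Lambda_{S\setminus\Pi}$ at distinct points, and
$$\Phi(t)=\Psi(\lambda^0+t\lambda^1)=t^{-d}\,\Psi(\lambda^1+t^{-1}\lambda^0)$$
satisfies conditions (1), (2) and (3) of \ref{key} for the subspaces $H_\Pi$ of $H=Z_S^*$. The remaining hypothesis of \ref{key} is \ref{sparse}. So $\Phi=0$, and therefore $\Omega_J=0$.
\end{proof}

\begin{proof}[Proof of \ref{pack}]
We use induction on $|E|$. Since a packing exists, the number
$$\sigma(X)=(a+2)r(X)+s(X)-|X|$$
is non-negative for every $X\subseteq E$.

Suppose that $\sigma(X)=0$ for some non-empty proper subset $X$. Then each part of each packing meets $X$ in a basis of $V_X$, or of $W_X$ in the case of $C$. So a packing of $E$ is the same thing as a packing of $X$, for the spaces $V_X$ and $W_X$, together with a packing of $E\setminus X$, for the spaces $V/V_X$ and $W/W_X$. A move in either factor is a move on $E$, and we conclude by induction.

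Assume now that $\sigma(X)>0$ for all non-empty proper subsets $X$. For $y\in K^{\widehat E}$ let $f(y)$ be the determinant of the linear map
$$\Lambda\to V^{\oplus a},\qquad \lambda\mapsto\sum_{\epsilon\in\widehat E}y_\epsilon\lambda_\epsilon v_\epsilon.$$
Let $\omega$ be the volume form on $\Lambda$ used to compute it, and write $d\lambda_{\epsilon_1}\wedge\dots\wedge d\lambda_{\epsilon_n}=\Delta(I)\,\omega$. By the Cauchy--Binet formula
$$f(y)=\sum_I\det(v_\epsilon)_{\epsilon\in I}\ \Delta(I)\prod_{\epsilon\in I}y_\epsilon,$$
where $I$ runs over the admissible sequences up to reordering. All the coefficients in this sum are non-zero. Let $f_\chi$ be the polynomial obtained by multiplying the term of $I$ by $\chi(I)$. We claim that $f_\chi$ vanishes on the hypersurface $f=0$.

If $f(y)=0$, then there is a non-zero $\lambda\in\Lambda$, with cyclic support $S$, such that
$$c=(y_\epsilon\lambda_\epsilon)_{\epsilon\in\widehat S}\in Z_S^{\oplus a}.$$
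The coordinates of $y$ indexed by $\widehat S$ are recovered from $(\lambda,c)$, and they do not change if this pair is rescaled. By \ref{span}, the points $y$ arising from a given $S$ form a set of dimension at most
$$\nu(S)+a(|S|-r(S))-1+a|E\setminus S|=a|E|-1-\sigma(S).$$
For $S\neq E$ this is less than the dimension of the hypersurface. So $E$ is cyclic, and a general point of any component of $f=0$ has the form $y_\epsilon=c_\epsilon/\lambda_\epsilon$, with $c\in Z_E^{\oplus a}$ and $\lambda\in\Lambda$ of full support. For the empty sequence $J$, Proposition \ref{zero} gives
$$0=\Omega_J=f_\chi(c/\lambda)\,\omega.$$
This proves the claim.

The polynomial $f$ has degree at most one in each variable, so it has no repeated factor. Hence $f$ divides $f_\chi$. Both are homogeneous of degree $n$, so $f_\chi$ is a scalar multiple of $f$. This means that $\chi$ is constant. Taking for $\chi$ the indicator function of a connected component, we obtain the theorem.
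\end{proof}

\section{Polymatroids and base rings}
\label{rings}

\begin{proof}[Proof of \ref{main}]
For $k=2$ there is nothing to prove, so let $a=k-2\geq1$. Extending scalars, we may represent $P$ and $Q$ by subspaces $V_1,\dots,V_m$ and $W_1,\dots,W_m$ over one algebraically closed field. Put $V=\sum V_i$ and $W=\sum W_i$.

Let $u$ be the common sum of the two sequences. Take $E=E_1\sqcup\dots\sqcup E_m$ with $|E_i|=u_i$, and for $e\in E_i$ choose general vectors $v_e\in V_i$ and $w_e\in W_i$. By Rado's theorem \cite[Chap.~11]{O}, a subset $X$ of $E$ is a basis of $V$ if and only if
$$(|X\cap E_1|,\dots,|X\cap E_m|)\in P,$$
and the same holds for $W$ and $Q$. Thus the sequences in $P^k\times Q$ with sum $u$ are exactly the images of the packings, with $p_1,p_2,q$ coming from $A_1,A_2,C$. A move of packings induces either the identity or a move of kind (a) or (b). So the result follows from \ref{pack}.
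\end{proof}

\begin{proof}[Proof of \ref{common}]
Take $k=a+2$. The points of $aP\cap(u-2P-Q)$ are the sums $p_3+\dots+p_k$ over the sequences with total $u$. A move (a) fixes such a sum, and a move (b) changes it by a difference of two unit vectors. This proves (1). For (2), take $a=1$, $u=(1,\dots,1)$ and $Q=(k-3)P$, where $P$ is the base set of $M$.
\end{proof}

Let now $F$ be any field, of any characteristic. The base ring $F[P]$ is the subalgebra of $F[x_1,\dots,x_m,t]$ generated by the monomials $x^pt$ with $p\in P$. It is graded by the exponent of $t$. Let $N(P,Q)$ be the $F[P]$-module spanned by the $x^ut^k$ with $k\geq2$ and $u\in kP+Q$.

\begin{corollary}
\label{quadrics}
Let $P$ and $Q$ be representable in characteristic $0$. Then:
\begin{itemize}
\item[(1)] $N(P,Q)$ has a linear presentation over $F[P]$.
\item[(2)] $F[P]$ is defined by quadrics.
\end{itemize}
\end{corollary}

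\begin{proof}
The module $N(P,Q)$ is generated by the $x^gt^2$ with $g\in2P+Q$. In multidegree $(u,k)$, the free module on these generators has a basis indexed by the pairs $(p,g)\in(k-2)P\times(2P+Q)$ with $p+g=u$. The relations are spanned by the differences of these basis elements. Associate with a sequence the pair $(p_3+\dots+p_k,\ p_1+p_2+q)$. A move (a) fixes it. A move (b) changes it by a monomial multiple of a relation of degree $3$. Hence (1) follows from \ref{main}.

For (2), take $Q=\{0\}$ and note that every move then changes only two terms of the sequence.
\end{proof}

\end{document}
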